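\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Wave systems with crossing light cones]
{Failure of almost global existence for systems of quasilinear wave equations with crossing light cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small solutions of quadratic quasilinear wave systems in $(1+3)$ dimensions exist almost globally when the light cones are round. We show that this theorem, which goes back to John and Klainerman, is false for anisotropic systems. For any two crossing light cones we give a symmetric system for which, for every $N$, compactly supported data of size $\ve$ in $H^N$ can blow up within a time that is polynomial in $1/\ve$. We also prove that, for arbitrary light cones, the lifespan for smooth data exceeds every power of $1/\ve$, and that no better general bound holds. The proofs adapt to hyperplanes the combination of ghost weighted local energy estimates and the scaling vector field used by Metcalfe and Rhoads.
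\end{abstract}

\maketitle

\section{Introduction}
This article concerns the lifespan of small solutions to systems of quasilinear wave equations in $(1+3)$ dimensions when each component has its own light cone. Given symmetric, positive definite $3\times3$ matrices $A_I$, put $\Box_I=\partial_t^2-\nabla\cdot A_I\nabla$ and consider
\begin{equation}\label{main}
\begin{cases}
\Box_Iu^I=F^I(u',u''),\quad (t,x)\in\R_+\times\R^3,\quad I=1,\dots,M,\\
u(0,\cdot)=f,\quad \partial_tu(0,\cdot)=g.
\end{cases}
\end{equation}
Here $u'=\partial u=(\partial_tu,\nabla u)$, and the nonlinearity is
\begin{equation}\label{quadratic}
F^I=b^{I,\alpha\beta}_{JK}\partial_\alpha u^J\partial_\beta u^K
+B^{I,\alpha\beta\gamma}_{JK}\partial_\gamma u^K\partial_\alpha\partial_\beta u^J,
\qquad
B^{I,\alpha\beta\gamma}_{JK}=B^{I,\beta\alpha\gamma}_{JK}=B^{J,\alpha\beta\gamma}_{IK},
\end{equation}
with $J,K$ summed from $1$ to $M$ and Greek indices from $0$ to $3$. The symmetry conditions are the usual ones that make energy estimates available. The data are smooth, supported in $\{|x|\le2\}$, and small:
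\begin{equation}\label{smallness}
\|f\|_{H^{N+1}}+\|g\|_{H^N}\le\ve.
\end{equation}
The lifespan $T_*(f,g)$ is the supremum of those $T$ for which \eqref{main} has a smooth solution on $[0,T]\times\R^3$.

If every $A_I$ is a multiple of the identity and $N$ is large, then solutions exist almost globally: $T_*\ge\exp(c/\ve)$. See John and Klainerman \cite{JK} and Klainerman \cite{K} for a single speed, and Klainerman and Sideris \cite{KS} and Keel, Smith, and Sogge \cite{KSS} for multiple speeds. This bound reflects the $t^{-1}$ decay of free waves, which holds for every $A_I$, so it is natural to expect it in general. The proofs, however, use rotations that commute with all of the $\Box_I$, and to our knowledge the anisotropic problem has remained open.

We show that the expected bound is false as soon as two of the cones cross. The example has five unknowns and two matrices:
\begin{equation}\label{example}
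\begin{cases}
\Box_1a_1=0,\qquad \Box_2a_2=0,\\
\Box_1v_1=(\partial_ta_1+\partial_ta_2)\,\partial_t^2v_2,\qquad
\Box_2v_2=(\partial_ta_1+\partial_ta_2)\,\partial_t^2v_1,\\
\Box_1z=(\partial_tz)^2+(\partial_tv_1)^2.
\end{cases}
\end{equation}
It is of the form \eqref{main}, \eqref{quadratic}, including the symmetry conditions.

\begin{theorem}\label{thm_upper}
Suppose that $A_1-A_2$ has both a positive and a negative eigenvalue, and consider \eqref{example}.
\begin{enumerate}
\item[(a)] For every $N$ there is a $\kappa<\infty$ so that, for all sufficiently small $\ve$, there are smooth data supported in $\{|x|\le2\}$ that satisfy \eqref{smallness} and have
\[T_*(f,g)\le\ve^{-\kappa}.\]
\item[(b)] Let $\omega(\ve)\to\infty$ as $\ve\to0$, however slowly. Then there are fixed smooth $f,g$ supported in $\{|x|\le2\}$ and a sequence $\ve_i\to0$ so that $T_*(\ve_if,\ve_ig)\le\ve_i^{-\omega(\ve_i)}$.
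\end{enumerate}
\end{theorem}

Our second result is the lower bound that replaces almost global existence. It requires no relation between the cones and no null condition.

\begin{theorem}\label{thm_lower}
Let the $A_I$ be arbitrary symmetric, positive definite matrices, and let $F$ be as in \eqref{quadratic}. Fix $k\in\mathbb N$ and $N=10k+20$. If $\ve$ is sufficiently small, then all smooth data that are supported in $\{|x|\le2\}$ and satisfy \eqref{smallness} have
\[T_*(f,g)\ge\ve^{-k}.\]
\end{theorem}

Thus, for fixed smooth data, $T_*(\ve f,\ve g)$ always grows faster than every power of $1/\ve$, and by Theorem~\ref{thm_upper}(b) nothing more is true in general. We make no attempt to match the exponents for a given $N$. We also do not decide whether an exponential bound holds for semilinear systems or for anisotropic cones that do not cross.

For a single equation, a lower bound by every power of $1/\ve$ was proved by John \cite{J83} shortly before \cite{JK}, and blow-up for $\Box z=(\partial_tz)^2$ is from \cite{J81}. Work on anisotropic systems, which is motivated by crystal optics, is more recent. Anderson \cite{And} proved global existence for a cubic system in $(1+2)$ dimensions with transversally crossing cones. Wang \cite{W} treated a three dimensional system whose components have the same speed in one direction. Klainerman and Wang \cite{KW} developed decay estimates based on translations and scaling alone and obtained global solutions for cubic and higher order nonlinearities. These works concern special or higher order interactions rather than general quadratic ones.

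Our method comes from Metcalfe and Rhoads \cite{MR}, who study systems with one light cone whose nonlinearity depends on $u$ itself. They use the scaling vector field to produce decay away from the cone, as in \cite{MTT}, and they exploit that decay with a ghost weight $e^{-\sigma_U(t-r)}$ in the manner of Alinhac \cite{Al}. The ghost weight is attached to the $r^p$ multiplier of \cite{DR}, which gives additional control of the good derivatives. Ghost weights that move at a speed different from that of the equation appear in \cite{KM}. Here no cone is shared by all of the components, so we run this scheme on hyperplanes. For Theorem~\ref{thm_lower}, scaling localizes each Fourier coefficient of the nonlinearity to a slab, on which a local energy estimate loses only a logarithm. For Theorem~\ref{thm_upper}, the ghost weight follows a ray of the other equation, and an exponential weight takes over the role of $r^p$.

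The mechanism behind Theorem~\ref{thm_upper} can be described informally. Crossing cones have a common tangent plane, which touches them along two different rays. Near that plane, $a_1$ and $a_2$ occupy two tubes of width $t^{1/2}$ that separate linearly in $t$. Let them have amplitude $\mu$, and let $v_1$ have frequency $\lambda$ and travel in the first tube. It then emits $v_2$, and the emitted waves add coherently because the plane is characteristic for both equations. In nonlinear optics this situation is called phase matching with walk-off. What is emitted at time $t$ reaches the second tube at a time comparable to $t^2$, with its radiation field multiplied by about $\lambda\mu$. The roles of the tubes are then exchanged. If $\lambda\mu$ is a positive power of $\lambda$, finitely many exchanges overcome the factor $\lambda^{-N}$ imposed by \eqref{smallness}. When $A_1=A_2$, the powers of $\lambda\mu$ merely sum to a phase shift. Our local energy estimate rules out such cancellation when the tubes separate.

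Notation is fixed below. Section~2 contains the local energy estimates, and Section~3 contains the estimates that come from scaling. Theorems~\ref{thm_upper} and \ref{thm_lower} are proved in Sections~4 and 5.

\subsection{Notation}
The only vector fields that we use are $Z=(\partial_t,\nabla,S)$, where $S=t\partial_t+x\cdot\nabla$. They satisfy
\begin{equation}\label{comm}
[\Box_I,\partial]=0,\qquad \Box_IS=(S+2)\Box_I,\qquad [S,\partial]=-\partial.
\end{equation}
We write $|Z^{\le m}u|=\sum_{|\alpha|\le m}|Z^\alpha u|$, and similarly for $\partial$ and $S$. Also $\la z\ra=(1+|z|^2)^{1/2}$. As in \cite{MR}, the ghost weights are built from
\[\sigma_U(z)=\frac{z}{U+|z|},\qquad \sigma_U'(z)=\frac{U}{(U+|z|)^2}.\]
We fix a smooth, nonincreasing $\beta$ with $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,\infty)$. The spatial and space-time Fourier transforms are $\hat G$ and $\tilde G$, and $\Lambda_I(\xi)=(\xi\cdot A_I\xi)^{1/2}$.

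We use the standard local theory for symmetric systems; see \cite{Kato} and \cite[Chapter 6]{H}. If $N\ge4$ and $\ve$ is small, there is a smooth solution on $[0,1]$ with $\|\partial\partial^{\le N}u\|_{L^\infty L^2}\lesssim\ve$. It continues smoothly for as long as $\|\partial\partial^{\le4}u(t)\|_{L^2}$ remains small. Smooth solutions with compactly supported data vanish for $|x|\ge C(1+t)$.

\section{Local energy estimates}
Write $x=(s,y)\in\R\times\R^2$ and $q=t-s$. Our first estimate says that a wave in the slab $0\le q\le1$ cannot linger near a line that drifts sideways within the slab.

\begin{theorem}\label{thm_ghost}
Let $\Box=\partial_t^2-\partial_s^2-\Delta_y$, and fix $d\in\R^2\setminus\{0\}$. Suppose that $w\in C^\infty([1,T]\times\R^3)$ vanishes for large $|x|$ and for $q\le0$. Then
\begin{multline}\label{ghost}
\sup_{1\le t\le T}\int_{q\le1}|\partial w|^2\,dx
+\sup_{U\ge1}\frac1U\int_1^T\!\!\int_{q\le1,\ |y-sd|\le U}|\partial w|^2\,dx\,dt\\
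\lesssim\|\partial w(1,\cdot)\|_{L^2}^2+\int_1^T\!\!\int_{q\le1}|\Box w||\partial_tw|\,dx\,dt,
\end{multline}
with a constant that depends only on $d$.
\end{theorem}

\begin{proof}
Fix $U\ge1$, and set
\[\theta=|d|t-\frac{d}{|d|}\cdot y,\qquad W=\exp\Bigl(-\frac{2q}{|d|}-\sigma_U(\theta)\Bigr),\qquad e=\frac12|\partial w|^2.\]
A direct calculation gives
\begin{equation}\label{identity}
W\partial_tw\,\Box w=\partial_t(We)-\nabla\cdot(W\partial_tw\nabla w)+WP,
\end{equation}
where
\[P=\frac1{|d|}\Bigl((\partial_tw+\partial_sw)^2+|\nabla_yw|^2\Bigr)
+\sigma_U'(\theta)\Bigl(|d|e+\partial_tw\,\frac d{|d|}\cdot\nabla_yw\Bigr).\]
Since $0<\sigma_U'\le1$ and $|\partial_tw||\nabla_yw|\le\frac{|d|}2e+\frac1{|d|}|\nabla_yw|^2$, the good derivatives absorb the cross term, and $P\ge\frac{|d|}2\sigma_U'(\theta)e$.

Integrate \eqref{identity} over $\{q\le1\}$ between the times $1$ and $t$. The flux through $q=1$ has density $W(e+\partial_tw\partial_sw)\ge0$ and may be dropped. We have $W\approx1$ for $0\le q\le1$. If in addition $|y-sd|\le U$, then $|\theta|\le U+|d|$, so $\sigma_U'(\theta)\gtrsim1/U$. Taking suprema in $t$ and $U$ gives \eqref{ghost}.
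\end{proof}

For the coupled equations in \eqref{example}, the planes on which $q$ is constant are not exactly characteristic. We compensate by tilting the boundary slightly.

\begin{lemma}\label{lem_pert}
Suppose that the $(s,s)$ entries of $A_1$ and $A_2$ equal $1$, that $T\ge3$, and that $h$ is smooth with
\begin{equation}\label{hsmall}
|h|+|\partial_th|<\frac1{4t\log T}\qquad\text{for }1\le t\le T,\ q\le1.
\end{equation}
Let $v=(v_1,v_2)$ be smooth, vanish for large $|x|$, and satisfy $\Box_1v_1=h\partial_t^2v_2+G_1$ and $\Box_2v_2=h\partial_t^2v_1+G_2$ in $\{q\le1\}$. Then
\[\sup_{1\le t\le T}\|\partial v(t)\|_{L^2(q\le1/2)}\lesssim\|\partial v(1)\|_{L^2(q\le1)}+\int_1^T\|G(t)\|_{L^2(q\le1)}\,dt.\]
\end{lemma}

\begin{proof}
Let $e_0=\frac12\sum_j((\partial_tv_j)^2+\nabla v_j\cdot A_j\nabla v_j)$ and $e=e_0-h\,\partial_tv_1\partial_tv_2$. Then $|e-e_0|\le|h|e_0$, and
\[\partial_te-\sum_j\nabla\cdot(\partial_tv_j\,A_j\nabla v_j)=\sum_jG_j\partial_tv_j-\partial_th\,\partial_tv_1\partial_tv_2.\]
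Integrate over $\{s\ge X(t)\}$, where $X(t)=t-1+\frac{\log t}{2\log T}$. This set contains $\{q\le1/2\}$ and is contained in $\{q\le1\}$. The $s$ component of $\sum_j\partial_tv_jA_j\nabla v_j$ is at most $e_0$ in size, while $X'e\ge(1+2|h|)(1-|h|)e_0\ge e_0$. The boundary term therefore has the favorable sign, and Gronwall's inequality completes the proof.
\end{proof}

For Theorem~\ref{thm_lower} we need a bound on slabs of every direction and speed. Given $T\ge3$, set
\[\|G\|_{\cG^p}=\sup_{\omega\in\mathbb S^2,\ a,c\in\R}\|G\|_{L^p(\{0\le t\le2T,\ |x\cdot\omega-ct-a|\le1\})}.\]
A ghost weight in $x\cdot\omega-ct$ controls waves in proportion to the velocity at which they cross the slab. That velocity now takes both signs, so we separate the signs in frequency and calculate the flux by Plancherel's theorem, as in the smoothing estimates of Kenig, Ponce, and Vega \cite{KPV}.

\begin{lemma}\label{lem_slab}
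Let $\Lambda=\pm\Lambda_I$ and $\Phi=\int e^{i(t\Lambda(\xi)+x\cdot\xi)}p(\xi)\,d\xi$, where $|p(\xi)|\le|\xi|^{-1}\la\xi\ra^{-3}$. Then $\|\Phi\|_{\cG^2}\lesssim(\log T)^{1/2}$.
\end{lemma}

\begin{proof}
After a rotation, which preserves the eigenvalues of $A_I$, we may take $\omega=e_1$. On the plane $x_1=ct+a$, the phase is $t(\Lambda+c\xi_1)+x'\cdot\xi'+a\xi_1$. For $\xi'\neq0$, the map $\xi_1\mapsto\Lambda+c\xi_1$ has the strictly monotone derivative $V=c+\partial_1\Lambda$, so it is injective on each of the sets $\{\pm V>1/T\}$. If $p$ is supported in one of these sets, a change of variables and Plancherel's theorem in $(t,x')$ give
\[\iint|\Phi(t,ct+a,x')|^2\,dx'\,dt=(2\pi)^3\int\frac{|p|^2}{|V|}\,d\xi.\]
We integrate this in $a$ over an interval of length $2$. For the part of $p$ with $|V|\le1/T$, we use conservation of the $L^2$ norm. The integral of $|\Phi|^2$ over the slab is thus $\lesssim\int|p|^2\min(T,|V|^{-1})\,d\xi$. Write $A_I^{1/2}\xi=\rho\vartheta$ with $\vartheta\in\mathbb S^2$. Then $V=c\pm A_I^{1/2}e_1\cdot\vartheta$, and hence $\int_{\mathbb S^2}\min(T,|V|^{-1})\,d\vartheta\lesssim\log T$ uniformly in $c$. The integral in $\rho$ converges.
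\end{proof}

\section{Sobolev estimates}
The scaling vector field will be used twice. It bounds a Fourier transform by integrals over slabs, and it gives a Sobolev estimate along rays through the origin. The latter is the part of the space-time Klainerman--Sobolev estimates of \cite{MTT,MR} that does not need rotations. We write $Y=(t,x)$ and $\zeta=(\tau,\xi)$.

\begin{lemma}\label{lem_scaling}
If $G\in C_c^\infty(\R^{1+3})$ is supported where $0\le t\le2T$, then
\begin{equation}\label{fourier}
|\tilde G(\zeta)|\lesssim|\xi|^{-1}\la\xi\ra^{-3}\la\zeta\ra^{-1}\|Z^{\le7}G\|_{\cG^1}.
\end{equation}
Moreover, there are fixed functions $\varrho_0,\varrho_1,\varrho_2$ so that, for all smooth $w$ and all $z\in\R$,
\begin{equation}\label{ray}
w(Y)=\sum_{l=0}^2\int_1^2\varrho_l(\theta)(S^lw)(\theta Y)\,d\theta,
\qquad\Bigl|\int_1^2\varrho_l(\theta)e^{i\theta z}\,d\theta\Bigr|\lesssim\la z\ra^{-2}.
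\end{equation}
\end{lemma}

\begin{proof}
With $z=\zeta\cdot Y$ we have $Sz=z$ and $e^{-iz}=(1-iz)^{-1}(1+S)e^{-iz}$. Integrating by parts twice and then summing over parallel slabs gives
\[|\tilde G(\zeta)|\lesssim\int\la\zeta\cdot Y\ra^{-2}|S^{\le2}G|\,dY\lesssim(1+|\xi|^{-1})\|S^{\le2}G\|_{\cG^1}.\]
Applying this to $\partial^\alpha G$ for $|\alpha|\le5$ proves \eqref{fourier}.

For \eqref{ray}, expand the derivatives in $w(Y)=\int_1^2(\theta-1)\partial_\theta^2[\beta(\theta)w(\theta Y)]\,d\theta$. Each resulting $\varrho_l$ is smooth on $[1,2]$ and vanishes at both endpoints, so two integrations by parts give the stated decay.
\end{proof}

Combining this with Lemma~\ref{lem_slab} yields a linear estimate whose norms do not refer to any light cone. With all norms taken over $0\le t\le2T$, let
\[\|u\|_m=\|\partial Z^{\le m}u\|_{\cG^2}+\|\partial Z^{\le m}u\|_{L^\infty L^2}+\|\la t\ra\partial Z^{\le m}u\|_{L^\infty L^\infty}.\]

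\begin{corollary}\label{cor_linear}
Let $G$ be as in Lemma~\ref{lem_scaling}, and let $\Box_Iu=G$ with $u=0$ for $t\le0$. Then
\[\|u\|_m\lesssim(\log T)^2\|Z^{\le m+9}G\|_{\cG^1}.\]
\end{corollary}

\begin{proof}
By \eqref{comm} it suffices to take $m=0$, and we normalize $\|Z^{\le9}G\|_{\cG^1}=1$. For $t\le4T$, Duhamel's formula reads
\[\widehat{\partial u}(t,\xi)=\sum_\pm\pi_\pm(\xi)\int_0^{4T}e^{\pm i\theta\Lambda_I(\xi)}\hat G(t-\theta,\xi)\,d\theta\]
with bounded vectors $\pi_\pm$. Fourier inversion then gives
\begin{equation}\label{superpose}
\partial u=\frac1{(2\pi)^4}\sum_\pm\int K(\nu)e^{it\nu}\int e^{i(\pm t\Lambda_I+x\cdot\xi)}\pi_\pm(\xi)\tilde G(\nu\pm\Lambda_I,\xi)\,d\xi\,d\nu,
\end{equation}
where $K(\nu)=\int_0^{4T}e^{-i\theta\nu}d\theta$. By \eqref{fourier},
\[|\tilde G(\nu\pm\Lambda_I,\xi)|\lesssim\la\nu\ra^{-1}|\xi|^{-1}\la\xi\ra^{-3},\qquad\text{while}\qquad\int|K(\nu)|\la\nu\ra^{-1}\,d\nu\lesssim\log T.\]
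Lemma~\ref{lem_slab} and Plancherel's theorem now bound the first two terms of $\|u\|_0$.

The functions $S\partial u$ and $S^2\partial u$ have representations like \eqref{superpose} with the same bounds. We insert all three into \eqref{ray}. The pointwise estimate is then reduced to
\[\int\la t\nu\pm t\Lambda_I(\xi)+x\cdot\xi\ra^{-2}|\xi|^{-1}\la\xi\ra^{-3}\,d\xi\lesssim\la t\ra^{-1}.\]
This is clear for $t\le1$. Otherwise, make a linear change of variables so that $\Lambda_I=|\xi|$, and use polar coordinates. If $|x|\ge t/2$, the angular integral of the first factor is $O((t|\xi|)^{-1})$. If $|x|\le t/2$, its radial integral is $O(t^{-1})$. Either bound suffices.
\end{proof}

\section{Proof of Theorem~\ref{thm_upper}}
By combining eigenvectors of $A_1-A_2$ whose eigenvalues have opposite signs, we find $\xi$ with
\[\xi\cdot A_1\xi=\xi\cdot A_2\xi=1,\qquad A_1\xi\ne A_2\xi.\]
Take linear coordinates $(s,x')$ on $\R^3$ with $s=\xi\cdot x$, and put $q=t-s$. Completing the square gives
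\[\Box_j=\partial_t^2-(\partial_s+c_j\cdot\nabla')^2-\nabla'\cdot\Sigma_j\nabla',\qquad c_1\neq c_2,\]
with positive definite $2\times2$ matrices $\Sigma_j$. So $\Box_j$ is the standard wave operator in the coordinates $(t,s,y_j)$, where $y_j=\Sigma_j^{-1/2}(x'-sc_j)$. With $j^*=3-j$ denoting the other index,
\begin{equation}\label{drift}
y_j=sd_j+\Sigma_j^{-1/2}\Sigma_{j^*}^{1/2}y_{j^*},\qquad d_j\neq0.
\end{equation}
In the variables $(q,s,y)$, with $y=y_j$, we have $\partial_t=\partial_q$, and the retarded solution of $\Box_jw=G$ is
\begin{equation}\label{retarded}
w(q,s,y)=\frac1{4\pi}\iint G(q-D,\bar s,\bar y)\,\frac{d\bar y\,d\bar s}R,\qquad
R=|(s-\bar s,y-\bar y)|,\quad D=R-(s-\bar s).
\end{equation}
Since $D\ge0$, each half-space $\{q\le q_0\}$ is a domain of determinacy for both operators.

We first work on a large spatial scale $L$, with data at $t=1$, and rescale afterward. Let $\lambda\ge L$. Throughout, $L$ is taken large compared with all of the integers that are fixed in the argument, and implicit constants are independent of $L$ and $\lambda$. Choose a nonzero real $\phi\in C_c^\infty((0,1/4))$ and a point $x_0$ with $\xi\cdot x_0=0$ and $|x_0|=L$. With $r_j=(s^2+|y_j|^2)^{1/2}$, define, for $t\ge1$, the smooth free waves
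\begin{equation}\label{free}
a_j^0=\frac{\phi(t-r_j)}{r_j},\qquad w_0=\frac{\psi(t-r_1(x-x_0))}{r_1(x-x_0)},\qquad\text{where }\psi(q)=\frac{\phi(q)\sin\lambda q}{\lambda}.
\end{equation}
These vanish for $q\le0$. The function $h_0=\partial_ta_1^0+\partial_ta_2^0$ satisfies $|\partial_t^ph_0|\lesssim1/t$. Within $\{q\le1\}$, it is supported in the two tubes
\[\cT_j=\{t\ge1,\ 0\le q\le1,\ |y_j|^2\le2s+1\},\]
which by \eqref{drift} are disjoint for large $s$.

We shall take $a_j=\mu a_j^0$ and expand $(v_1,v_2)$ in powers of $\mu$. Let $j_n=1$ for even $n$ and $j_n=2$ for odd $n$. For $n\ge1$, let $w_n$ solve
\begin{equation}\label{iterates}
\Box_{j_n}w_n=h_0\,\partial_t^2w_{n-1}
\end{equation}
with vanishing data. The supports of $h_0$ and $w_0$ do not meet before a time $cL$, with $c>0$. Hence, for $n\ge1$, both $w_n$ and the right side of \eqref{iterates} vanish for $t\le cL$ and for $q\le0$.

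\subsection{Boundedness}
Let $\|w\|_{X_j}^2$ denote the left side of \eqref{ghost} in the coordinates $(t,s,y_j)$, with $d=d_j$, on an arbitrary finite time interval.

\begin{lemma}\label{lem_bounded}
For all $n,p\ge0$, uniformly in the time interval,
\[\|\partial_t^pw_n\|_{X_{j_n}}\lesssim L^{-n/4}\lambda^{n+p}.\]
\end{lemma}

\begin{proof}
The case $n=0$ is immediate from \eqref{ghost}. Let $\cT_j^\tau=\cT_j\cap\{\tau\le t\le2\tau\}$. By \eqref{drift}, $|y_j-sd_j|\lesssim\tau^{1/2}$ on $\cT_{j^*}^\tau$. The two terms of the norm therefore give
\[\|\partial w\|_{L^2(\cT_j^\tau)}\lesssim\tau^{1/2}\|w\|_{X_j},\qquad
\|\partial w\|_{L^2(\cT_{j^*}^\tau)}\lesssim\tau^{1/4}\|w\|_{X_j}.\]
On either tube, the second bound applies to one of $w_n$, $w_{n-1}$ and the first applies to the other. Using \eqref{ghost} for $\partial_t^pw_n$ and summing over dyadic $\tau$, we get
\[\|\partial_t^pw_n\|_{X_{j_n}}^2\lesssim\sum_{\tau\gtrsim L}\tau^{-1}\tau^{1/2}\tau^{1/4}\,\|\partial_t^pw_n\|_{X_{j_n}}\sum_{l\le p+1}\|\partial_t^lw_{n-1}\|_{X_{j_{n-1}}}.\]
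The sum in $\tau$ is $O(L^{-1/4})$, and the lemma follows by induction.
\end{proof}

\subsection{Growth}
Each iteration gains $L^{-1/4}$ in energy. We now show that there is no such gain in the amplitude within the tubes at late times. For $q\le1$, $s\ge1$, and $|\eta|\le2$, set
\[[w]_j(q,s,\eta)=s\,w\big|_{(q,\,s,\,y_j=\sqrt{2s}\,\eta)},\]
where our functions are extended by zero to all $q\le0$. To isolate the highest power of $\log s$, we use the differences $\Delta_\ell P(s)=P(e^\ell s)-P(s)$, taken at fixed $q$ and $\eta$. We write $O^*(E)$ for a quantity that is bounded by $C\lambda^CE$, uniformly in $q,s,\eta$, where $C$ is independent of $L$ and $\lambda$.

\begin{lemma}\label{lem_growth}
Let $\delta_n=2^{-n}/6$. There are constants $\kappa_n>0$, independent of $L$ and $\lambda$, so that the functions
\[U_0=\psi,\qquad U_{n+1}(q)=\kappa_n\int_0^q\phi'U_n''\]
satisfy, for all $n,p\ge0$ and $0<\ell\le1$,
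\begin{align}
[\partial_t^pw_n]_{j_n}&=O^*\bigl((1+\log s)^n\bigr),\label{own}\\
[\partial_t^pw_n]_{j_n^*}&=O^*(s^{-1/3}),\label{other}\\
\Delta_\ell^n[\partial_t^pw_n]_{j_n}&=\ell^nU_n^{(p)}(q-|\eta|^2)+O^*(s^{-\delta_n}).\label{leading}
\end{align}
\end{lemma}

\begin{proof}
The claims are trivial for bounded $s$, so we take $s$ large. At $y_j=\sqrt{2s}\,\eta$, we have $t-r_j=q-|\eta|^2+O(1/s)$, and this point lies outside of $\cT_{j^*}$. Thus
\begin{equation}\label{hprofile}
[\partial_t^ph_0]_j=\phi^{(p+1)}(q-|\eta|^2)+O(1/s).
\end{equation}
The same calculation proves the case $n=0$ when $s\ge L^2$. Indeed, moving the center to $x_0$ changes $t-r_1$ by $O(Ls^{-1/2})$, and $[\partial_t^pw_0]_2=0$. When $s\le L^2$, it is enough to note that $[\partial_t^pw_0]_j=O^*(1)$ and $L\le\lambda$.

Assume the lemma for $n$. Put $j=j_{n+1}$, $d=d_j$, $w=\partial_t^pw_{n+1}$, and $G=\partial_t^p(h_0\partial_t^2w_n)$, so that \eqref{retarded} holds. In $\{q\le1\}$, write $G=G^*+G^0$, where $G^*$ is supported in $\cT_{j^*}$ and $G^0$ in $\cT_j$. Both vanish for $\bar s\le cL-1$. By \eqref{own} and \eqref{other},
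\begin{equation}\label{sizes}
|G^*|+|\partial_qG^*|=O^*(\bar s^{-2}\log^n\bar s),\qquad
|G^0|+|\partial_qG^0|=O^*(\bar s^{-7/3}).
\end{equation}
The cross sections of the tubes have area $O(\bar s)$. Only $D\le1$ contributes to \eqref{retarded}. Since $D\ge2(\bar s-s)$, $|y-\bar y|^2=D(2(s-\bar s)+D)$, and $d\bar y/R=2\pi\,dR$ on radial integrands, we have on that set
\begin{equation}\label{causal}
\bar s\le s+1,\qquad|y-\bar y|^2\le2s+1,\qquad\int_{D\le1}\frac{d\bar y}R\le2\pi.
\end{equation}

\medskip\noindent\emph{The other tube.} At the points that define $[w]_{j^*}$, we have $y=sd+O(s^{1/2})$. By \eqref{causal}, $G^0$ does not contribute, and $G^*$ contributes only where $|s-\bar s|\lesssim s^{1/2}$. Hence $w=O^*(s^{-3/2}\log^ns)$, which gives \eqref{other} for $n+1$.

\medskip\noindent\emph{Reduction to a single integral.} Now let $y=\sqrt{2s}\,\eta$. If $\bar s\lesssim s^{1/2}$ and $\bar y$ lies in either cross section, then
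\begin{equation}\label{fresnel}
\frac sR=1+O(s^{-1/2}),\qquad D=\frac{|y-\bar y|^2}{R+s-\bar s}=\Bigl|\eta-\frac{\bar y}{\sqrt{2s}}\Bigr|^2+O(s^{-1/2}).
\end{equation}

Consider $G^0$ first. For $\bar s\le s^{1/2}$, \eqref{fresnel} gives $D=|\eta|^2+O(s^{-1/4})$. For $\bar s\ge s^{1/2}$, the integral of $s/R$ over the part of the cross section where $D\le1$ is $O(\bar s)$. This follows from $R\ge s/2$ when $\bar s\le s/2$ and from \eqref{causal} otherwise. By \eqref{sizes}, the contribution of $G^0$ to $[w]_j$ is therefore
\[I_0+O^*(s^{-1/6}),\qquad I_0=\frac1{4\pi}\iint G^0(q-|\eta|^2,\bar s,\bar y)\,d\bar y\,d\bar s.\]
Note that $I_0$ is $O^*(1)$ and is independent of $s$.

On the support of $G^*$, we have $\bar y=\bar sd+O(\bar s^{1/2})$, so \eqref{causal} forces $\bar s\lesssim s^{1/2}$. In that range, $D=|\eta-\bar sd/\sqrt{2s}|^2+O(s^{-1/4})$. Define
\[P(q,\bar s)=\bar s\int G^*(q,\bar s,\bar y)\,d\bar y,\qquad
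I(s)=\frac1{4\pi}\int_0^\infty P\Bigl(q-\Bigl|\eta-\frac{\bar sd}{\sqrt{2s}}\Bigr|^2,\bar s\Bigr)\frac{d\bar s}{\bar s}.\]
The last integrand also vanishes unless $\bar s\lesssim s^{1/2}$. Using \eqref{sizes} again, we obtain
\begin{equation}\label{reduced}
[w]_j=I(s)+I_0+O^*(s^{-1/6}).
\end{equation}
As $P=O^*(\log^n\bar s)$, this gives \eqref{own} for $n+1$.

\medskip\noindent\emph{The leading term.} Let $J=\det(\Sigma_j^{-1/2}\Sigma_{j^*}^{1/2})$. Changing variables by \eqref{drift} gives
\[P=2J\sum_{l=0}^p\binom pl\int_{|\bar\eta|\le2}[\partial_t^lh_0]_{j^*}[\partial_t^{p-l+2}w_n]_{j^*}\,d\bar\eta.\]
If $\chi$ vanishes on $(-\infty,0]$, then $\int_{\R^2}\chi(q-|\bar\eta|^2)\,d\bar\eta=\pi\int_0^q\chi$. So \eqref{hprofile} and the inductive hypothesis, with $\ell/2$ in place of $\ell$, yield
\begin{equation}\label{Plimit}
\Delta_{\ell/2}^nP=(\ell/2)^nQ(q)+O^*(\bar s^{-\delta_n}),\qquad Q(q)=2\pi J\int_0^q(\phi'U_n'')^{(p)}.
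\end{equation}
Hence $\Delta_{\ell/2}^{n+1}P=O^*(\bar s^{-\delta_n})$. Replacing $p$ by $p+1$ shows that its $q$ derivative obeys the same bound. It vanishes for $\bar s\le1$, since $L$ is large.

The substitution $\bar s=\sqrt{2s}\,\theta$ shows that applying $\Delta_\ell$ to $I$ amounts to applying $\Delta_{\ell/2}$ to $P$. Thus
\[\Delta_\ell^{n+1}I=\frac1{4\pi}\int_0^\infty(\Delta_{\ell/2}^{n+1}P)\Bigl(q-\Bigl|\eta-\frac{\bar sd}{\sqrt{2s}}\Bigr|^2,\bar s\Bigr)\frac{d\bar s}{\bar s}.\]
Replacing the first argument by $q-|\eta|^2$ introduces an error of size
\[O^*\Bigl(\int_1^\infty\bar s^{-\delta_n}\min(1,\bar s/\sqrt s)\,\frac{d\bar s}{\bar s}\Bigr)=O^*(s^{-\delta_n/2}).\]
The remaining integral telescopes, because $\int_0^\infty\Delta_{\ell/2}E\,d\bar s/\bar s=\frac\ell2E(\infty)$ when $E$ vanishes near $0$ and has a limit at infinity. By \eqref{Plimit},
\[\Delta_\ell^{n+1}I=\frac{(\ell/2)^{n+1}}{4\pi}Q(q-|\eta|^2)+O^*(s^{-\delta_{n+1}}).\]
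Together with \eqref{reduced}, this is \eqref{leading} for $n+1$, with $\kappa_n=2^{-n-2}J$.
\end{proof}

\subsection{Convergence}
We now transfer the growth from one iterate to the solution. Singling out a term of such an expansion is familiar from ill-posedness arguments; see, e.g., \cite{BT}. Given $N$, set
\[m=N+2,\qquad\lambda=L^{m+1/8},\qquad n=8m(m+2)+16.\]
Then $j_n=1$. Fix $\kappa\ge2$, depending only on $N$ and the $A_j$, so large that the error in \eqref{leading} with $p=\ell=1$ is $O(1)$ for $s\ge L^\kappa$. Put
\[T=L^\kappa,\qquad T'=e^{n+3}T,\qquad\cR=\{0\le q\le1/2,\ T\le s\le e^{n+1}T,\ |y_1|^2\le2s\}.\]

The function $U_n'$ is a fixed positive multiple of
\[(\phi'\partial_q)^n\psi'=\pm\lambda^n(\phi')^n\phi\cos\lambda q+O(\lambda^{n-1}).\]
So it is supported in $(0,1/4)$, and $\|U_n'\|_{L^2}\gtrsim\lambda^n$. Since $dt\,dx$ is a constant multiple of $s\,dq\,d\eta\,ds$, \eqref{leading} gives
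\begin{equation}\label{large_iterate}
\|\partial_tw_n\|_{L^2(\cR)}^2\gtrsim\int_T^{eT}\!\!\int_0^{1/2}\!\!\int_{|\eta|\le1}\bigl|\Delta_1^n[\partial_tw_n]_1\bigr|^2\,d\eta\,dq\,\frac{ds}s\gtrsim\lambda^{2n}.
\end{equation}

For $0\le\mu\le L^{-m}$, let $v^\mu$ solve the second line of \eqref{example} with $a_j=\mu a_j^0$ and with the Cauchy data of $(w_0,0)$ at $t=1$. This is a linear system, and $h=\mu h_0$ satisfies \eqref{hsmall} with $T'$ in place of $T$. For an integer $\bar n\ge n$, let
\[\bar v_j^\mu=\sum_{l\le\bar n,\ j_l=j}\mu^lw_l.\]
The difference $v^\mu-\bar v^\mu$ has zero data and solves the same system with the forcing term $\mu^{\bar n+1}h_0\partial_t^2w_{\bar n}$ in one component. Since $\mu\lambda\le L^{1/8}$, Lemmas~\ref{lem_pert} and \ref{lem_bounded} give
\[\|\partial_t(v_1^\mu-\bar v_1^\mu)\|_{L^2(\cR)}\lesssim T^{1/2}(\log T)(\mu\lambda)^{\bar n+1}L^{-\bar n/4}\le T^{1/2}(\log T)L^{(1-\bar n)/8}.\]
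We fix $\bar n\ge\max(n,4\kappa+2)$, so that this is $O(1)$.

The map $\mu\mapsto\partial_t\bar v_1^\mu$ is a polynomial with values in $L^2(\cR)$. Its degree is at most $\bar n$, which does not depend on $L$. By Lagrange interpolation and \eqref{large_iterate}, its maximum on $[0,L^{-m}]$ is $\gtrsim L^{-mn}\|\partial_tw_n\|_{L^2(\cR)}\gtrsim L^{n/8}$. We fix $\mu$ at which the maximum is attained and define
\begin{equation}\label{choice}
a_j=\mu a_j^0,\qquad v=(\lambda L)^{-m}v^\mu.
\end{equation}
These solve the first two lines of \eqref{example}. As $(\lambda L)^{-m}L^{n/8}\ge L^2$, we conclude that
\begin{equation}\label{large}
\iint_\cR(\partial_tv_1)^2\,dx\,dt\gtrsim L^4.
\end{equation}

\subsection{Blow-up}
A test function argument, in the style of \cite{MP}, shows that the last equation of \eqref{example} cannot sustain a source as large as \eqref{large}.

\begin{lemma}\label{lem_test}
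There is a constant $C_*$, independent of $L$, with the following property. If \eqref{example} has a smooth solution on $[1,T']\times\R^3$ whose data vanish for $s\ge L$, then
\[\iint_\cR(\partial_tv_1)^2\,dx\,dt\le C_*L^3.\]
\end{lemma}

\begin{proof}
By uniqueness in backward cones, first the $a_j$, then the $v_j$, and then $z$ vanish for $q\le-L$. Let $\chi=\beta(2q)\chi_0(s/T,y_1/\sqrt T)$, where $\chi_0\in C_c^\infty((1/2,e^{n+2})\times\R^2)$ is a fixed nonnegative function for which $\chi=1$ on $\cR$. Then $z\chi^4$ has compact support in $\{1<t<T'\}$. In the variables $(q,s,y_1)$, we have $\Box_1=2\partial_q\partial_s-\partial_s^2-\Delta_{y_1}$, so $|\Box_1\chi^4|\lesssim T^{-1}\chi^2$. Since $\chi$ is nonincreasing in $q$,
\[|z|\chi^2\le\int_{-L}^1|\partial_tz|\chi^2\,dq.\]
The part of the support of $\chi$ where $q\ge-L$ has volume $O(LT^2)$. Integration by parts and the Schwarz inequality thus give
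\[\iint\bigl((\partial_tz)^2+(\partial_tv_1)^2\bigr)\chi^4=\iint z\,\Box_1\chi^4
\lesssim\frac LT\iint|\partial_tz|\chi^2\lesssim L^{3/2}\Bigl(\iint(\partial_tz)^2\chi^4\Bigr)^{1/2}.\]
Absorbing the last factor into the left side proves the lemma.
\end{proof}

Take the data of \eqref{choice} at $t=1$, together with zero data for $z$. They are supported where $|s|\le1$. By \eqref{large} and Lemma~\ref{lem_test}, there is no smooth solution on $[1,T']\times\R^3$ when $L$ is large. The system \eqref{example} is invariant under
\begin{equation}\label{rescale}
(a,v,z)\mapsto(L^{-1}a,v,z)(1+Lt,Lx).
\end{equation}
Let $\mathcal D_{N,L}$ denote the rescaled data. They are supported in $\{|x|\le3/2,\ |s|\le1/L\}$, and their norm in $H^{N+1}\times H^N$ is
\[\lesssim\mu L^N+(\lambda L)^{N+1-m}\lesssim L^{-2}.\]
For large $L$, this norm is at most $1/L$, and the lifespan is at most $T'/L\le L^\kappa$. Part (a) follows with $L=1/\ve$.

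\subsection{Fixed data}
For part (b), we first observe that the bound $T_*\le L^\kappa$ survives two successive changes to $\mathcal D_{N,L}$. We check this after undoing \eqref{rescale}, with $h=\partial_ta_1+\partial_ta_2$.

First, we may add smooth data that are supported in $\{|x|\le3,\ s<1\}$ and are sufficiently small in $H^{11}\times H^{10}$, depending on $N$ and $L$. Indeed, \eqref{hsmall} (with $T'$) and $\iint_\cR(\partial_tv_1)^2>C_*L^3$ are strict inequalities. They involve only $a$ and $v$, which solve linear equations and depend continuously on the data on $[1,T']$.

Second, we may then add any smooth data that are compactly supported in $\{s<0\}$. At $t=1$, these lie in $\{q>1\}$, so $h$ is unchanged in $\{q\le1\}$. If there were a smooth solution on $[1,T']$, Lemma~\ref{lem_pert}, applied to the change in $v$, would show that $\partial_tv_1$ is unchanged on $\cR$. This would contradict Lemma~\ref{lem_test}.

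Fix $i_0\ge10$ large. For $i\ge i_0$, let $\mathcal D_i$ be the translate of $\mathcal D_{i,L_i}$ by $-2^{-i}$ in the $s$ direction, and let $\kappa(i)$ be the exponent that corresponds to $N=i$. Set
\[\ve_i=L_i^{-1/2},\qquad(f,g)=\sum_{i\ge i_0}\ve_i^{-1}\mathcal D_i.\]
The $i$th term has norm at most $\ve_i$ in $H^{i+1}\times H^i$. We can therefore choose the $L_i\ge4^i$ inductively, so large that $\omega(\ve_i)\ge2\kappa(i)$ and that, for each $i$, the sum of the terms with index greater than $i$ is small enough for the first observation. Then $f$ and $g$ are smooth and supported in $\{|x|\le2\}$. The data $\ve_i(f,g)$ consist of $\mathcal D_i$, this small tail, and the terms with smaller index, which are supported in $\{s<-2^{-i}\}$. After a translation, the two observations give
\[T_*(\ve_if,\ve_ig)\le L_i^{\kappa(i)}=\ve_i^{-2\kappa(i)}\le\ve_i^{-\omega(\ve_i)}.\]
This finishes the proof of Theorem~\ref{thm_upper}. \qed

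\section{Proof of Theorem~\ref{thm_lower}}
Corollary~\ref{cor_linear} loses vector fields, so we iterate only finitely many times and then compare the result with the solution. The use of a high order approximation for this purpose goes back to \cite{J83}. We abbreviate \eqref{main} as $\Box u=F(u)$, and we set $T=\ve^{-k}$ and $\delta=\ve(\log T)^4$.

Let $u$ be the local solution, and put $w=(1-\beta(2t))u$. Then $w=0$ for $t\le1/2$, $w=u$ for $t\ge1$, and
\[\Box w=F(w)+G_0,\]
where $G_0$ is smooth and supported in a fixed compact subset of $\{1/2\le t\le1\}$. By the local theory, $\|Z^{\le N-1}G_0\|_{\cG^1}\lesssim\ve$. Let $u_0=0$, and let $u_{i+1}$ solve
\[\Box u_{i+1}=\beta(t/T)F(u_i)+G_0,\qquad u_{i+1}=0\text{ for }t\le0.\]

\subsection{Boundedness}
We claim that
\begin{equation}\label{picard}
\|u_i\|_{N-10i}\lesssim\delta,\qquad\|u_i-u_{i-1}\|_{N-10i}\lesssim\delta^i,\qquad1\le i\le k+1.
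\end{equation}
For $i=1$, this is Corollary~\ref{cor_linear}. We have $Z^\alpha[\beta(t/T)]=O(1)$, and $F$ is quadratic. So \eqref{comm} and the Schwarz inequality on each slab give
\[\bigl\|Z^{\le m+9}\bigl[\beta(t/T)(F(u_i)-F(u_{i-1}))\bigr]\bigr\|_{\cG^1}
\lesssim\bigl(\|u_i\|_{m+10}+\|u_{i-1}\|_{m+10}\bigr)\|u_i-u_{i-1}\|_{m+10}.\]
Corollary~\ref{cor_linear} and induction then show that $\|u_i\|_{N-10i}\lesssim\ve(\log T)^2$ and that each difference is smaller than the bound for the previous one by a factor $O(\delta)$. This proves \eqref{picard}.

\subsection{Convergence}
Let $\bar u=u_{k+1}$ and $v=w-\bar u$. For $t\le T$, as long as $u$ exists,
\[\Box v=F(\bar u+v)-F(\bar u)+E,\qquad E=F(u_{k+1})-F(u_k),\]
and $v$ has zero data. Since $N-10(k+1)=10$, \eqref{picard} gives
\[\|\partial\partial^{\le5}\bar u(t)\|_{L^\infty}\lesssim\delta\la t\ra^{-1},\qquad
\int_0^T\|\partial^{\le4}E\|_{L^2}\,dt\lesssim\delta^{k+2}\log T\lesssim\ve^{k+3/2}.\]
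Let $\mathcal E(t)=\|\partial\partial^{\le4}v(t)\|_{L^2}$, and suppose that $\mathcal E\le\ve^{k+1}$ on $[0,t_0]$, where $t_0\le T$. Move $B^{I,\alpha\beta\gamma}_{JK}\partial_\gamma w^K\partial_\alpha\partial_\beta v^J$ to the left side. The symmetry in \eqref{quadratic}, the standard energy inequality, and $H^2\subset L^\infty$ yield
\[\mathcal E(t)\lesssim\ve^{k+3/2}+\int_0^t\bigl(\delta\la t'\ra^{-1}+\mathcal E(t')\bigr)\mathcal E(t')\,dt',\qquad t\le t_0.\]
The factor in parentheses has integral $O(\delta\log T+\ve)$, which is small. By Gronwall's inequality, $\mathcal E\lesssim\ve^{k+3/2}$ on $[0,t_0]$, which improves the assumed bound. By continuity, $\mathcal E\le\ve^{k+1}$ for as long as $u$ exists within $[0,T]$. Then $\|\partial\partial^{\le4}u(t)\|_{L^2}\lesssim\delta$ by \eqref{picard}, and the solution continues to $T=\ve^{-k}$. \qed

\end{document}
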